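\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\Omega}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{obs}[teo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\begin{document}
\title{Where the Serrin condition fails: sharp boundary regularity of generalized minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a domain that is not mean convex, the least area graph may detach from its Dirichlet data. We find, in every dimension, the optimal regularity of its trace on the part of the boundary with negative mean curvature. For smooth data the trace is of class $C^1$ and its gradient has modulus of continuity $1/|\log r|$. This cannot be improved on any domain that fails to be mean convex. We also describe the edge of the detachment set. Its regular part is a $C^1$ hypersurface, along which the graph leaves the data at the universal rate $\pi r/|\log r|$. For generic data the remaining part has dimension at most $n-3$, and is empty for $n=2$.
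\end{abstract}

\section{Introduction}

Throughout, $\W\subset\R^n$, $n\ge2$, is a bounded domain with $C^\infty$ boundary, and $\Hc$ is the mean curvature of $\partial\W$, positive for balls. Given $\varphi\in C^\infty(\partial\W)$, we consider the Dirichlet problem
\begin{equation}\label{dir}
\M u:=\diver\left(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\right)=0\ \text{ in }\W,\qquad u=\varphi\ \text{ on }\partial\W .
\end{equation}
By the work of Finn \cite{Finn} and Jenkins--Serrin \cite{JS}, it is solvable for all $\varphi$ exactly when $\Hc\ge0$. Serrin \cite{Serrin} found the corresponding condition for prescribed mean curvature, and Alvarez--Sa Earp \cite{AS} proved its necessity in a large class of Riemannian manifolds. These results say that the data are lost where the condition fails. Our subject is the way in which they are lost.

The \emph{generalized solution} of \eqref{dir} is the minimizer $u\in BV(\W)$ of
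\[
\int_\W\sqrt{1+|Du|^2}+\int_{\partial\W}|u-\varphi| .
\]
It exists, is smooth in $\W$, and attains the data wherever $\Hc>0$. In particular it is unique, and ordered data give ordered solutions \cite{Giusti}. We write $u^*$ for its trace, $\Gamma$ for the graph of $\varphi$, and $\partial^-\W=\{y\in\partial\W:\Hc(y)<0\}$. Two theorems on its boundary behaviour will be used.
\begin{itemize}
\item[(S)] (Simon \cite{Simon}.) The function $u$ extends continuously to $\W\cup\partial^-\W$, and $u^*$ is locally Lipschitz on $\partial^-\W$.
\item[(B)] (Bourni \cite{Bourni}.) Complete the graph of $u$ by the part of $\partial\W\times\R$ enclosed between its trace and $\Gamma$. The result is a $C^{1,\alpha}$ hypersurface $S$ with boundary $\Gamma$.
\end{itemize}

Lau--Lin \cite{LL} observed that $S$ solves an obstacle problem, and Lin \cite{Lin} used this to study the trace in two dimensions. Recently De Lellis--De Philippis--Figalli \cite{DDF} investigated planar domains with analytic data. Where $u^*\neq\varphi$, the interior theory of free boundaries is available. The difficult points are those at which the trace rejoins the data, since there the free boundary meets the fixed one. For the Laplacian, Shahgholian--Uraltseva \cite{SU} proved that such a meeting is tangential and $C^1$, without an explicit modulus, and it is known that $C^{1,\mathrm{Dini}}$ regularity can fail (see \cite[Ch.~8]{PSU}, and \cite{Indrei} for nonlinear operators). We know of no published result giving the optimal regularity of $u^*$ for smooth data, or the structure of the set where detachment begins.

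One consequence of our results is a regularity counterpart of the Jenkins--Serrin theorem.

\begin{teo}[Sharp Jenkins--Serrin type regularity criterion]\label{criterion}
The trace $u^*$ is of class $C^{1,\mathrm{Dini}}$ for all smooth data if, and only if, $\W$ is mean convex. If $\W$ is not mean convex, there are smooth data and a point of $\partial^-\W$ near which every modulus of continuity $\omega$ of $\nabla u^*$ satisfies $\omega(r)\ge c/|\log r|$ for small $r$, with $c>0$.
\end{teo}

The main result requires some terminology.

\begin{defi}
The \emph{detachment set} is $D=\{y\in\partial^-\W:u^*(y)\ne\varphi(y)\}$, and its \emph{edge} is $E=\partial D\cap\partial^-\W$. For $y\in D$, we denote by $\rho(y)$ the distance from $(y,\varphi(y))$ to the part of $\Gamma$ lying over $E$.
\end{defi}

\begin{teo}[main theorem]\label{main}
Let $u$ be the generalized solution of \eqref{dir}.
\begin{enumerate}[label=(\alph*)]
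\item The trace is of class $C^1$ on $\partial^-\W$. For every compact $K\subset\partial^-\W$ there is $C$ such that
\[
|\nabla u^*(y)-\nabla u^*(y')|\le\frac{C}{\big|\log|y-y'|\big|},\qquad y,y'\in K,\quad 0<|y-y'|<\tfrac12 .
\]
\item The edge is a disjoint union $E=\Reg\cup\Sing$, with $\Reg$ relatively open. Near each $y_0\in\Reg$, the edge is a $C^1$ hypersurface of $\partial\W$ having $D$ on one side, and
\begin{equation}\label{rate}
\frac{|u^*(y)-\varphi(y)|}{\sqrt{1+|\nabla\varphi(y)|^2}}=(\pi+o(1))\,\frac{\rho(y)}{|\log\rho(y)|}\qquad\text{as }D\ni y\to y_0 .
\end{equation}
\item If $y_0\in\Sing$, then $|u^*(y)-\varphi(y)|=O(|y-y_0|^{2-\eps})$ for every $\eps>0$.
\end{enumerate}
\end{teo}

To leading order, the left side of \eqref{rate} is the distance from the graph of the trace to $\Gamma$. Thus the rate of detachment depends neither on the dimension, nor on the curvature of $\partial\W$, nor on the data.

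The logarithm comes from a resonance. Near the edge, the vertical part of $S$ is a thin wedge, which acts on the linearized equation as a source quadratic in its slope $\bb$. As a function of $\tau=|\log r|$, the slope at scale $r$ then obeys $\dot\bb\approx-|\bb|\bb/\pi$. The idea of following a quadratic coefficient through the scales is due to Andersson--Shahgholian--Weiss \cite{ASW}, who used it for a different problem.

\section{Further sharp regularity results}

Singular points are exceptional. Fix $\psi\in C^\infty(\partial\W)$ with $0\le\psi\le1$, such that $\psi=1$ on $\partial^-\W$ and $\psi=0$ near some point where $\Hc>0$. Every $\W$ admits such a function.

\begin{teo}[Generic regularity of the edge]\label{generic}
Let $u_s$ be the generalized solution with data $\varphi+s\psi$. For almost every $s\in\R$, the set $\Sing$ of $u_s$ has Hausdorff dimension at most $n-3$ if $n\ge3$, and is empty if $n=2$.
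\end{teo}

The proof follows the scheme of Figalli--Ros-Oton--Serra \cite{FRS} for the interior obstacle problem.

Our analysis is local, and it applies wherever the Serrin condition for prescribed mean curvature fails strictly. In a Riemannian manifold we have to assume the analogues of (S) and (B).

\begin{teo}[Prescribed mean curvature]\label{riem}
Let $\W$ be a smooth domain in a Riemannian manifold, let $H$ and $\varphi$ be smooth, and let $\M u=nH(x,u)$ in $\W$. Assume that, near $y_0\in\partial\W$, the function $u$ is continuous up to the boundary with Lipschitz trace, and its completed graph is a $C^1$ hypersurface with boundary $\Gamma$. If $y_0\in\partial\{u^*<\varphi\}$ and
\[
(n-1)\Hc(y_0)<nH(y_0,\varphi(y_0)),
\]
then statements (a)--(c) hold in a neighbourhood of $y_0$, which takes the place of $\partial^-\W$. The constant in \eqref{rate} is again $\pi$.
\end{teo}

We do not prove these two hypotheses in Riemannian manifolds. Nor do we treat points where $\Hc=0$, or decide whether $\Sing$ is generically empty for $n\geq3$.

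\section{Proof of the main regularity theorem}\label{sec3}

We write $X=(x,t)\in\R^{n-1}\times\R$ and $B_r^+=B_r\cap\{t>0\}$. We identify $\partial\W$ locally with $\R^{n-1}$ by a chart, and denote its inner unit normal by $\nu$. The first proposition expresses $S$ as a graph over the cylinder $Z=\partial\W\times\R$, following \cite{LL}.

\begin{prop}\label{reduction}
Let $y_0\in E$. After possibly changing the signs of $u$ and $\varphi$, we have $g:=\varphi-u^*\ge0$ near $y_0$, and near $(y_0,\varphi(y_0))$
\[
S=\{(x+w(x,t)\nu(x),\ \varphi(x)-t):t\ge0\}.
\]
Here $w\ge0$, $\{w=0\}=\{0\le t\le g(x)\}$, and $w\in W^{2,p}$ up to $\{t=0\}$ for all $p<\infty$. Moreover,
\begin{equation}\label{obst}
a^{ij}w_{ij}=f\,\chi_{\{w>0\}},
\end{equation}
where $a^{ij}=A^{ij}(X,w,\nabla w)$ and $f=F(X,w,\nabla w)>0$, with $A^{ij}$ and $F$ smooth. The matrix $A^{ij}(X,0,0)$ is the inverse of the metric of $Z$.

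If instead $y_0\in D$, the same description holds in a full neighbourhood of $X=(y_0,g(y_0))$.
\end{prop}

\begin{proof}
The hypersurface $S$ contains vertical segments ending on $\Gamma$ arbitrarily near $(y_0,\varphi(y_0))$. By (B) it is tangent to $Z$ at that point. Changing signs, we may assume that its tangent half-space lies below $\Gamma$. This gives the representation with $w\in C^1$, and (S) identifies $\{w=0\}$.

In $\{t>g\}$, the function $w$ solves the Euler--Lagrange equation of the area in Fermi coordinates of $Z$. This has the form $\diver\mathbf A(X,w,\nabla w)=\mathbf B(X,w,\nabla w)$, with $\mathbf A(X,0,0)=0$. Since $g$ is Lipschitz and $w=|\nabla w|=0$ on $\{0<t\le g\}$, the equation holds weakly in $\{t>0\}$ with right side $\mathbf B\chi_{\{w>0\}}$. Difference quotients and the $L^p$ theory \cite[Ch.~8, 9]{GT} give $w\in W^{2,p}$ and \eqref{obst}. Finally, $F(X,0,0)=-(n-1)\Hc(x)>0$. The case $y_0\in D$ is identical.
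\end{proof}

In particular, $a^{ij}$ and $f$ belong to $C^\alpha$ for every $\alpha<1$. We work in a small neighbourhood. Constants depend on its size, on the data of \eqref{obst} and on the Lipschitz constant of $g$, but not on the points or scales considered.

A point $Y\in\overline{\{w>0\}}$ is a \emph{touching point} if $w(Y)=|\nabla w(Y)|=0$. These are the free boundary points $(x,g(x))$ with $g(x)>0$, together with the points $(x,0)$ where $g=w_t=0$. In the half-space $\{t\ge0\}$ we have
\begin{align}
\sup_{B_r(Y)}w&\ge cr^2&&\text{if }Y\in\overline{\{w>0\}},\label{nondeg}\\
\sup_{B_r(Y)}w&\le Cr^2&&\text{if $Y$ is a touching point.}\label{growth}
\end{align}
The first estimate is the maximum principle for $w-c|X-Y|^2$ in $\{w>0\}$. For the second, call the supremum $m(r)$. It suffices to show that $m(r/2)\le\max\{Cr^2,m(r)/4\}$. If this failed for every $C$, the functions $w(Y+r\,\cdot)/m(r/2)$ would subconverge in $C^1$ to a nontrivial nonnegative solution of a homogeneous equation. The limit would vanish on the flat boundary, if there is one, and would vanish with its gradient at the origin. This contradicts the strong maximum principle or Hopf's lemma.

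To \emph{normalize at $X_0$} means to divide $w$ by $f(X_0)$ and to make an affine change of variables, depending continuously on $X_0$, which sends $X_0$ to $0$, makes $a^{ij}(0)=\delta^{ij}$, and keeps the fixed boundary horizontal with the domain above it. We then put $w_r(X)=r^{-2}w(rX)$. If $B_r$ contains a touching point, then \eqref{growth} bounds $w_r$ in $W^{2,2n}$ on the part of $B_2$ where it is defined. Hence
\begin{equation}\label{pert}
\Delta w_r=\chi_{\{w_r>0\}}+\xi,\qquad\|\xi\|:=\|\xi\|_{L^{2n}}\le C_\alpha r^\alpha\quad(\alpha<1).
\end{equation}

A \emph{model solution} is a function $\bar v\ge0$ with $\Delta\bar v=\chi_{\{\bar v>0\}}$. For any model solution, Kato's inequality gives
\begin{equation}\label{kato}
\Delta|w_r-\bar v|\ge-|\xi| .
\end{equation}
The \emph{replacement} of $w_r$ is the model solution with the same boundary values on $B_2$, or on $B_2^+$. It satisfies $|w_r-\bar v|\le Cr^{1/2}$. The set $\{w_r=0\}$ lies under a Lipschitz graph, so \eqref{nondeg}, applied to both functions, yields:
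\begin{itemize}
\item[(R)] a free boundary point of $w_r$ at distance more than $Cr^{1/4}$ from the boundary of the domain lies within $Cr^{1/4}$ of a free boundary point of $\bar v$.
\end{itemize}

We first deal with scales smaller than the distance to $\Gamma$.

\begin{lema}\label{interior}
There is $\beta>0$ such that $g$ is differentiable wherever $g(x)>0$, and
\[
|g(x')-g(x)-\nabla g(x)\cdot(x'-x)|\le C|x'-x|^{1+\beta}\qquad\text{for }|x'-x|\le c\,g(x)^{11/10}.
\]
\end{lema}

\begin{proof}
Normalize at $(x,g(x))$, take $r\le c\,g(x)$, and let $\bar v$ be the replacement of $w_r$ in $B_2$. It has a free boundary point $\bar Y$ with $|\bar Y|\le Cr^{1/4}$. The function $w_r$ vanishes on a cone of fixed aperture with vertex $0$. By nondegeneracy, $\bar v$ vanishes at the points of that cone lying farther than $Cr^{1/4}$ from its boundary.

Caffarelli's theorem \cite{Caf}, \cite[Ch.~4, 6]{PSU} states that if the zero set of a bounded model solution is thick at a suitable fixed scale around a free boundary point, then near that point the free boundary is $C^{1,\delta}$ and the solution is $C^{2,\delta}$ up to it, with uniform bounds. For small $r$ it applies at $\bar Y$. Thus, for some unit vector $e$,
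\[
\big|\bar v(X)-\tfrac12((X-\bar Y)\cdot e)_+^2\big|\le C|X-\bar Y|^{2+\delta}.
\]
It follows that $\sup_{B_1}|w_{\theta r}-\frac12(X\cdot e)_+^2|\le C\theta^\delta+Cr^{1/4}\theta^{-2}$ for $0<\theta<1$.

Take $\theta=r^{1/10}$. For some $\beta>0$ and all $\sigma\le c\,g(x)^{11/10}$, we obtain unit vectors $e_\sigma$ with $\sup_{B_1}|w_\sigma-\frac12(X\cdot e_\sigma)_+^2|\le C\sigma^{2\beta}$. Comparing dyadic scales shows that $e_\sigma$ converges at the rate $\sigma^{2\beta}$, so it may be replaced by its limit. By \eqref{nondeg}, the free boundary in $B_{\sigma/2}$ lies within $C\sigma^{1+\beta}$ of a fixed hyperplane. As $g$ is Lipschitz, this is the assertion.
\end{proof}

For $q\in\R$ define the one-dimensional model solutions
\[
W_q(t)=\tfrac12(t-q)_+^2\quad(q\ge0),\qquad W_q(t)=\tfrac12t^2-qt\quad(q\le0).
\]
For $t\ge0$ they satisfy $|W_q-(\frac12t^2-qt)|\le\frac12q^2$. In the next three lemmas, $w$ is normalized at a point of $\{t=0\}$, and
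\[
\phi_r=w_r-\tfrac12t^2,\qquad\Lambda_r=\{w_r=0\},\qquad\Delta\phi_r=-\chi_{\Lambda_r}+\xi .
\]

\begin{lema}\label{blowup}
For every $\eta>0$ there is $\sigma>0$ such that $\sup_{B_2^+}|\phi_r|\le\eta$ whenever $r\le\sigma$ and $\overline B_{\sigma r}$ contains a touching point.
\end{lema}

\begin{proof}
By \eqref{nondeg}--\eqref{pert} and compactness, it suffices to show that a model solution $v$ in $\{t>0\}$, with zero boundary values, quadratic growth and a touching point at $0$, equals $t^2/2$.

For a horizontal vector $e$, the function $|v_e|$ is subharmonic, vanishes on $\{t=0\}$ and grows at most linearly. By Green's formula,
\[
I(R)=R^{-1}\int_{\partial B_1\cap\{t>0\}}t\,|v_e(RX)|
\]
is nondecreasing, and it is bounded. Let $v_\infty$ be a subsequential limit of $R^{-2}v(R\,\cdot)$ as $R\to\infty$. Its function $I$ is constant, so $|\partial_ev_\infty|$ is harmonic, hence equal to $\lambda t$ for some $\lambda\ge0$. If $\lambda>0$, then $\partial_ev_\infty=\pm\lambda t$, which contradicts $v_\infty\ge0$. Therefore $I\equiv0$, and $v$ depends only on $t$. The touching point forces $v=W_0$.
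\end{proof}

\begin{lema}\label{onestep}
Assume \eqref{pert}, and let $\sup_{B_2^+}|\phi_r|\le N$ and $\|\xi\|\le N^2$, with $N$ small. There is a harmonic function $h$ in $B_{3/2}^+$, vanishing on $\{t=0\}$, such that $|h|\le N$ and $|\phi_r-h|\le CN^2$. Put $q=-h_t(\cdot,0)$. For $(x,t)\in\overline{B_{3/2}^+}$ with $|x|\le1$:
\begin{enumerate}[label=(\roman*)]
\item $w_r(x,t)>0$ if $t>q_+(x)+CN^{5/4}$, and $w_r=0$ near $(x,t)$ if $t<q(x)-CN^{5/4}$;
\item $|\partial_tw_r(x,0)-q_-(x)|\le CN^{3/2}$, where $q_-=\max\{-q,0\}$;
\item $|t-q(x)|\le CN^{5/4}$ if $(x,t)$ is a touching point.
\end{enumerate}
\end{lema}

\begin{proof}
The Green potential of $\xi$ in a half-ball is at most $C\|\xi\|t$ in absolute value, and that of $\chi_{\Lambda_r}$ is nonnegative. Comparing $\phi_r$ with its harmonic extension in $B_2^+$ gives
\begin{equation}\label{thin}
w_r\ge\tfrac12t^2-C\Big(\sup_{B_2^+}|\phi_r|+\|\xi\|\Big)t\qquad\text{in }B_{3/2}^+ .
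\end{equation}
Hence $\Lambda_r\cap B_{3/2}^+\subset\{t\le CN\}$. By comparison with a function of $t$ alone, the Green potential of this set in $B_{3/2}^+$ is at most $CN^2$. We take for $h$ the harmonic extension of $\phi_r$ in $B_{3/2}^+$.

By odd reflection, $h=-tq(x)+O(Nt^3)$ and $|q|+|\nabla q|\le CN$ in $B_{5/4}^+$. Fix $|x_0|\le1$ and put $\ell=\sqrt N$. On $B_\ell^+(x_0)$ we get $|w_r-W_{q(x_0)}|\le CN^2$. This difference vanishes on $\{t=0\}$ and satisfies \eqref{kato}. Therefore
\begin{equation}\label{oned}
|w_r-W_{q(x_0)}|\le C\big(N^2/\ell+\|\xi\|\big)t\le CN^{3/2}t\qquad\text{in }B_{\ell/2}^+(x_0).
\end{equation}
This gives (ii). For $t\le CN$ the error in \eqref{oned} is $O(N^{5/2})$. The first part of (i) follows from this and \eqref{thin}. The second part follows from \eqref{nondeg} in a ball of radius $CN^{5/4}$. At a touching point, \eqref{oned} also gives $q_-\le CN^{3/2}$, and (iii) follows from (i).
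\end{proof}

The next lemma is the core of the proof. Let $\Sigma=\partial B_1\cap\{t>0\}$ and define
\[
\bb(r)=-\kappa\int_\Sigma\phi_r\,t\,x\ \in\R^{n-1},\qquad\kappa^{-1}=\int_\Sigma t^2x_1^2=\frac{|\mathbb S^{n-1}|}{2n(n+2)} .
\]
Thus $-t\,\bb(r)\cdot x$ is the orthogonal projection of $\phi_r$ onto the span of the $tx_i$. Put
\[
R(r)=\sup_{B_2^+}|\phi_r+t\,\bb(r)\cdot x| .
\]

\begin{lema}\label{key}
There is $r_1>0$ with the following properties. If $Y$ is a touching point, then
\begin{equation}\label{logbound}
\sup_{B_2^+}|\phi_r|\le\frac C{|\log r|}\qquad\text{for }|Y|^{19/20}\le r\le r_1,\ r>0.
\end{equation}
If $Y=0$, exactly one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item There is a unit vector $\ee\in\R^{n-1}$ such that, as $r\to0$,
\[
\bb(r)=\frac{\pi\,\ee}{|\log r|}+O(|\log r|^{-5/4}),\qquad R(r)=O(|\log r|^{-5/4}).
\]
\item $\sup_{B_2^+}|\phi_r|\le C_\mu r^\mu$ for every $\mu<1$.
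\end{enumerate}
Among the touching points on $\{t=0\}$, those of type (I) form a relatively open set. On it $\ee$ is continuous, and the error terms are locally uniform.
\end{lema}

\begin{proof}
We first show that the remainder $R$ is of lower order than $\bb$. We then derive a differential equation for $\bb$, and finally integrate it.

\medskip\noindent\textbf{Step 1.}
We shall choose small constants $\theta$, $\gamma\le1/40$, $\eta$ and $r_0$, in this order. Put $N(r)=\sup_{B_2^+}|\phi_r|+r^\gamma$. For $|Y|^{19/20}\le r\le r_0$ we have $|Y|/r\le r^{1/19}\le N^2$ and $\|\xi\|\le N^2$. By Lemma \ref{blowup}, we may assume $\sup|\phi_r|\le\eta$ in this range, and also $r_0^\gamma\le\eta$.

Apply Lemma \ref{onestep}. Part (iii), at the point $Y/r$, gives $|q(0)|\le CN^{5/4}$. Spherical harmonics of different degrees are orthogonal, so
\[
\bb(r')=\nabla q(0)+O\big(N^2(r/r')^2\big)\qquad\text{for }r'\le r.
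\]
The harmonic function $h+t\,\bb(r)\cdot x$ is bounded by $R+CN^2$. Interior estimates and its Taylor expansion at $0$ give
\begin{gather}
q(x)=\bb(r)\cdot x+O(R+N^2)\quad\text{for }|x|\le1,\label{qb}\\
R(\theta r)\le C\theta R(r)+C_\theta N(r)^{5/4},\qquad|\bb(\theta r)-\bb(r)|\le C_\theta N(r)^2.\label{rec}
\end{gather}
Fix $\theta\le1/4$ with $C\theta\le1/8$, and then $\gamma$ with $\theta^\gamma\ge3/4$. Define
\[
Q(r)=|\bb(r)|+\eta\,(r/r_0)^\gamma,\qquad\text{so that }\ r^\gamma\le Q\le C\eta .
\]
On $[\theta r_0,r_0]$ we have $R\le C_0Q$, with $C_0$ independent of $\eta$. Suppose this holds at some $r$. Then $N(r)\le CQ(r)$, and for $\eta$ small, \eqref{rec} gives
\[
Q(\theta r)\ge\tfrac12Q(r),\qquad R(\theta r)\le\tfrac18R(r)+CQ(r)^{5/4}\le C_0Q(\theta r).
\]
By induction, these inequalities hold in the whole range. They also show that the ratio $R/Q^{5/4}$ at $\theta r$ is at most half its value at $r$ plus a constant. With $\eta$ and $r_0$ now fixed, we conclude that
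\begin{equation}\label{slave}
N\le CQ,\qquad R\le CQ^{5/4}.
\end{equation}

\medskip\noindent\textbf{Step 2.}
The functions $tx_i$ are harmonic, homogeneous of degree two, and vanish on $\{t=0\}$. Green's formula gives
\[
r\,\bb'(r)=-\kappa\int_{B_1^+}t\,x\,\Delta\phi_r=\kappa\int_{\Lambda_r\cap B_1^+}t\,x+O(r^{1/2}).
\]
By Lemma \ref{onestep}(i), \eqref{qb} and \eqref{slave}, the set $\Lambda_r$ agrees with $\{0\le t\le(\bb\cdot x)_+\}$ up to an error $O(Q^{5/4})$ in height. Hence
\[
\int_{\Lambda_r\cap B_1^+}t\,x=\frac12\int_{|x|<1}(\bb\cdot x)_+^2\,x\,dx+O(Q^{9/4}).
\]
We have $\int_{|x|<1}(x_1)_+^3\,dx=|\mathbb S^{n-1}|/(\pi n(n+2))$. In the variable $\tau=|\log r|$, it follows that
\begin{equation}\label{ode}
\frac{d\bb}{d\tau}=-\frac1\pi|\bb|\,\bb+O(Q^{9/4}),\qquad Q\le|\bb|+Ce^{-\gamma\tau}.
\end{equation}

\medskip\noindent\textbf{Step 3.}
By Lemma \ref{blowup}, $|\bb|$ is uniformly small for large $\tau$ in our range. So there is $\tau_1=|\log r_1|$ such that, if $\tau\ge\tau_1$ and $|\bb|\ge e^{-\gamma\tau}$, then
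\begin{equation}\label{ineq}
-\gamma|\bb|<\frac{d|\bb|}{d\tau}\le-\frac{|\bb|^2}{2\pi}.
\end{equation}
For $C$ large, the second inequality prevents $|\bb|$ from reaching $C/\tau$. Together with \eqref{slave}, this proves \eqref{logbound}.

Let now $Y=0$, and suppose that $|\bb(\tau_2)|>e^{-\gamma\tau_2}$ for some $\tau_2\ge\tau_1$. By the first inequality in \eqref{ineq}, this persists for all later $\tau$. Then $Q\le C|\bb|\le C/\tau$, and \eqref{ode} gives
\[
\frac d{d\tau}\frac1{|\bb|}=\frac1\pi+O(\tau^{-1/4}),\qquad\left|\frac d{d\tau}\frac{\bb}{|\bb|}\right|\le C\tau^{-5/4}.
\]
Integration yields (I). The strict inequality at $\tau_2$ holds also at nearby touching points on $\{t=0\}$. This gives the openness and the uniformity, and $\ee$ is continuous as a locally uniform limit of continuous functions.

If there is no such $\tau_2$, then $\sup|\phi_r|\le Cr^\gamma$ by \eqref{slave}. It remains to improve the exponent. Suppose $\sup|\phi_r|\le Cr^\lambda$ with $0<2\lambda<1$. Lemma \ref{onestep} applies with $N=Cr^\lambda$, by \eqref{pert} with $\alpha=2\lambda$. The distance $R'(r)$ from $\phi_r$ to the span of $t,tx_1,\dots,tx_{n-1}$ therefore satisfies
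\[
R'(\vartheta r)\le C\vartheta R'(r)+C_\vartheta r^{2\lambda}\qquad(0<\vartheta\le\tfrac14).
\]
For $\vartheta$ small this gives $R'\le Cr^{2\lambda}$. Summing over scales, we find a polynomial $P$ in that span with $|w-\frac12t^2-P|\le C|X|^{2+2\lambda}$. Since $\phi_r\to0$, we have $P=0$. The exponent has doubled, and (II) follows after finitely many steps.
\end{proof}

To pass from \eqref{logbound} to a gradient bound, we use Caffarelli's method of directional monotonicity \cite{Caf}.

\begin{lema}\label{cone}
Let $\bar v$ be a model solution in $B_2^+$ that vanishes on $\{t=0\}$, with $|\bar v-t^2/2|\le N$ and $N$ small. Then any two of its free boundary points in $B_{1/2}^+$ satisfy $|t-t'|\le CN|x-x'|$.
\end{lema}

\begin{proof}
The function $\phi=\bar v-t^2/2$ satisfies $\phi\,\Delta\phi\ge0$. Caccioppoli's inequality gives $\|\nabla\phi\|_{L^2(B_{3/2}^+)}\le CN$. For a horizontal unit vector $e$, the function $|\bar v_e|$ is subharmonic and vanishes on $\{t=0\}$. Hence $|\bar v_e|\le C_1N$ in $B_1^+$.

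Let $\eps_0=1/(20n)$. For small $N$, $\bar v$ is $C^1$-close to $t^2/2$ in $B_1^+$, so there
\[
V:=\bar v_t-\bar v-\frac{\eps_0}{C_1N}\,\bar v_e\ge-2\eps_0 .
\]
Suppose that $V(X_0)<0$ for some $X_0\in B_{1/2}^+$. The function $V+|X-X_0|^2/(2n)$ is harmonic in $\{\bar v>0\}\cap B_{1/2}(X_0)$ and negative at $X_0$. But it is nonnegative on the boundary of that set, because $V\ge0$ on the fixed and free boundaries and $1/(8n)>2\eps_0$. This is impossible. Thus $|\nabla_x\bar v|\le CN\bar v_t$ in $B_{1/2}^+$, which implies the claim.
\end{proof}

\noindent\textit{Proof of the main regularity theorem.}
(a) Off $\overline D$ we have $u^*=\varphi$. Near a point of $D$, Lemma \ref{interior} shows that $u^*\in C^{1,\beta}$. So we work near a point of $E$, and claim that
\begin{equation}\label{grad}
|\nabla g(x)|\le\frac C{|\log g(x)|}\qquad\text{where }g(x)>0.
\end{equation}
Normalize at $(x,0)$. Let $Y$ be the image of $(x,g(x))$, and put $r=|Y|^{19/20}$. By \eqref{logbound}, Lemma \ref{cone} applies to the replacement of $w_r$ with $N=C/|\log g(x)|$. The point $Y/r$ has height comparable to $r^{1/19}$, which is much larger than $r^{1/4}$. We may therefore use (R) at $Y/r$ and at nearby free boundary points. For $|x'-x|=\sigma:=c\,g(x)^{11/10}$ this gives
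\[
|g(x')-g(x)|\le CN\sigma+Cr^{5/4}.
\]
Here $r^{5/4}\le Cg(x)^{19/16}$, and $19/16>11/10$. Lemma \ref{interior} now gives $|\nabla g(x)|\le CN+Cr^{5/4}/\sigma+C\sigma^\beta$, which proves \eqref{grad}.

It follows that $g\in C^1$, with $\nabla g=0$ on $\{g=0\}$. Take two points with $g(x)\ge g(x')$, and let $d=|x-x'|$. If $d\le g(x)^2$, Lemma \ref{interior} at both points gives $|\nabla g(x)-\nabla g(x')|\le Cd^\beta$. Otherwise $g(x)<\sqrt d$, and \eqref{grad} bounds both gradients by $C/|\log d|$. This proves (a).

\smallskip
(b), (c) The function $G=g-w_t(\cdot,0)$ is continuous, and $w_t(\cdot,0)=0$ where $g>0$. Thus $D=\{G>0\}$ locally, while $T=\{G=0\}$ is the set of touching points on $\{t=0\}$. In particular $E\subset T$. Let $\Reg$ and $\Sing$ consist of the points of $E$ of type (I) and (II), respectively. Statement (c) follows from (II), \eqref{pert} and \eqref{thin}.

Normalize at a point $z\in T$ of type (I). The normalized coordinates are orthonormal for the metric of $Z$ at $z$. The variable $x$ runs along $\Gamma$, and the normalized height is the original one divided by $\sqrt{1+|\nabla\varphi(z)|^2}$. The normalization tilts vertical segments, but on $\Lambda_r$ this moves $x$ by $O(N)$ and $q$ by only $O(N^2)$. Lemma \ref{onestep} and \eqref{qb}, with $r=2|x|$, therefore give
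\begin{equation}\label{exp}
\frac{g(x)}{\sqrt{1+|\nabla\varphi(z)|^2}}=\frac{\pi(\ee\cdot x)_++o(|x|)}{\big|\log|x|\big|},\qquad
w_t(x,0)=\frac{\pi(\ee\cdot x)_-+o(|x|)}{\big|\log|x|\big|},
\end{equation}
where $w$ is normalized. These expansions are locally uniform in $z$.

Given $\eps>0$, we deduce that $G>0$ on $\{\ee\cdot x>\eps|x|\}$ and $G<0$ on $\{\ee\cdot x<-\eps|x|\}$, in a neighbourhood of $z$ of locally uniform size. Near $y_0\in\Reg$, each line parallel to $\ee(y_0)$ therefore meets $T$ exactly once. The resulting graph is differentiable at every point, with continuous normal $\ee$. So $T$ is a $C^1$ hypersurface that has $D$ on one side, and $E=T$ there. Finally, for $y\in D$ near $y_0$, apply \eqref{exp} at the point $z$ that realizes $\rho(y)$. Then $\ee\cdot x=(1+o(1))|x|=(1+o(1))\rho(y)$, and \eqref{rate} follows. \hfill$\square$

\begin{obs}
Theorem \ref{riem} has the same proof. Its hypotheses are what Proposition \ref{reduction} uses of (S) and (B), and they give $F(X,0,0)=nH-(n-1)\Hc>0$. The rest of this section relies only on that proposition.
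\end{obs}

\section{Proof of the generic theorem and of the criterion}

\noindent\textit{Proof of Theorem \ref{generic}.}
The function $v_s=u_s-s$ has data $\varphi-s(1-\psi)$. These equal $\varphi$ on $\partial^-\W$ and are nonincreasing in $s$. We restrict $s$ to a bounded interval.

\medskip\noindent\textbf{Step 1.}
Let $s<s'$. On a boundary patch where $\psi=0$ and $\Hc>0$, the data are attained, and $v_s-v_{s'}=s'-s$. Local barriers and the interior gradient estimate make the $v_s$ uniformly Lipschitz near that patch, and on compact subsets of $\W$. There $v_s-v_{s'}\ge0$ solves a uniformly elliptic linear equation. The boundary and interior Harnack inequalities \cite[Ch.~8]{GT} give
\begin{equation}\label{sep}
v_s-v_{s'}\ge c_K(s'-s)\qquad\text{on every compact }K\subset\W .
\end{equation}

\medskip\noindent\textbf{Step 2.}
Fix $\eps\in(0,\frac1{10})$. The pairs $(y,s)$ such that $y$ is a singular point of $u_s$ form a countable union of sets $\mathcal E$ with the following properties. The points $y$ lie in one small coordinate patch. The sign in Proposition \ref{reduction} is the same for all pairs, and by symmetry we assume that no change of sign is needed. The neighbourhoods and constants of Section \ref{sec3} are uniform. We claim that
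\begin{equation}\label{clean}
|s-s'|\le C|y-y'|^{2-2\eps}\qquad\text{for }(y,s),(y',s')\in\mathcal E .
\end{equation}

Let $s<s'$, and let $w,w'$ represent the completed graphs of $v_s,v_{s'}$. We use the coordinates of Proposition \ref{reduction}, translated so that $y'=0$. Because the surfaces are graphs over $\W$, both functions are nondecreasing in $t$. So $v_{s'}\le v_s$ implies $d:=w-w'\ge0$.

Given a small $k>0$, part (c) provides a fixed $r_*$ such that $w'>0$ on the cone $\{t>\frac k4|X|\}\cap B_{4r_*}$. By \eqref{growth} and Schauder estimates, $\nabla^2w'$ is bounded on $\{t>\frac k2|X|\}\cap B_{2r_*}$. Subtracting the two equations, we see that $d$ solves there a uniformly elliptic linear equation with bounded coefficients. Their bounds do not increase as $r_*$ decreases.

The value $w'(0,r_*)$ is bounded below. Hence \eqref{sep} and the interior Lipschitz bound for $v_s$ give $d(0,r_*)\ge c(s'-s)$. By Harnack's inequality, a bound of the same form holds on $\{t\ge k|X|\}\cap\partial B_{r_*}$.

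Put $\zeta=t-k|X|$. Where $\zeta>0$, we have $\zeta\le|X|$, $|\nabla\zeta|\ge\frac12$ and $|\nabla^2\zeta|\le Ck/|X|$. So $\zeta^{1+\eps}$ is a subsolution there, provided that we choose $k$ small in terms of $\eps$ and the ellipticity, and then $r_*$ small. The maximum principle in this small domain yields
\[
d(0,\delta)\ge c(s'-s)\,\delta^{1+\eps}\qquad(0<\delta<r_*).
\]

On the other hand, by (II), near a singular point $z$ the corresponding function differs from $\frac12\lambda(z)t^2$ by $O(|X-z|^{3-\eps})$. Here $\lambda(z)=F(z,0,0)/A^{tt}(z,0,0)$ is smooth and independent of $s$. Thus $d(0,\delta)\le C\delta^{3-\eps}$ for $\delta\ge|y-y'|$. Letting $\delta$ decrease to $|y-y'|$ proves \eqref{clean}.

\medskip\noindent\textbf{Step 3.}
Cover the patch by $Cr^{1-n}$ balls of radius $r=2^{-j}$. By \eqref{clean}, the values of $s$ for which the slice $\mathcal E_s$ meets a given ball lie in an interval of length $Cr^{2-2\eps}$. If $n_j(s)$ counts the intervals containing $s$, then $\int n_j\,ds\le Cr^{3-n-2\eps}$. Consequently
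\[
\sum_j2^{-j(n-3+3\eps)}\,n_j(s)<\infty\qquad\text{for almost every }s.
\]
For such $s$, the slice has dimension at most $n-3+3\eps$ if $n\ge3$. If $n=2$, then $n_j(s)=0$ for large $j$, and the slice is empty. Taking countable unions and letting $\eps\to0$ finishes the proof. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{criterion}.}
If $\W$ is mean convex, then $u^*=\varphi$ by \cite{JS}. Otherwise fix $y_0\in\partial^-\W$ and a small $a>0$. Choose smooth data with $0\le\varphi\le1$, $\varphi(y_0)=1$, and support in $B_a(y_0)$. We show that $u^*(y_0)<\frac12$, by the two-barrier argument of \cite{JS}, which is also used in \cite{AS}.

Let $\Psi\ge0$ be the decreasing half-catenoid centred at $y_0$, vertical on $\partial B_a(y_0)$ and vanishing at distance $\operatorname{diam}\W$. Its maximum tends to $0$ with $a$. Replace $u$ by $\min\{u,\Psi\}$ outside $B_a(y_0)$. By convexity of the area and the divergence theorem for $\nabla\Psi/\sqrt{1+|\nabla\Psi|^2}$, this does not increase the functional. Indeed, the unit flux through $\partial B_a(y_0)$ pays for the new jump, and $\varphi\le\Psi$ on the remaining boundary. By uniqueness, $u\le\Psi$ outside $B_a(y_0)$.

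Inside $B_a(y_0)$, the function $u$ is continuous up to $\partial\W$. Let $d$ be the distance to $\partial\W$. On $B_a(y_0)\cap\{d>\delta\}$, the function $\max\Psi+C(\sqrt a-\sqrt{d-\delta})$ is a supersolution for $C$ large, independent of $a$ and $\delta$, because $\Hc(y_0)<0$. It is vertical on $\{d=\delta\}$, so it lies above $u$. Letting $\delta\to0$ gives $u^*(y_0)\le\max\Psi+C\sqrt a<\frac12$.

For $-\frac12<s<0$ we have $s\le u_s\le u$. The open set $\{y\in\partial^-\W:u_s^*<\varphi+s\}$ therefore contains $y_0$ and is contained in $B_a(y_0)$. Its boundary lies in the edge of $u_s$. This boundary has positive $(n-2)$-dimensional measure, which for $n=2$ means that it is nonempty. By Theorem \ref{generic}, the edge has a regular point for almost every such $s$.

At that point $\nabla(u_s^*-\varphi)=0$. If $\omega$ is a modulus of continuity of $\nabla u_s^*$ nearby, then $|u_s^*-\varphi-s|\le C r(\omega(r)+r)$ at distance $r$. Comparing with \eqref{rate} along the normal to the edge gives $\omega(r)\ge c/|\log r|$, and such a modulus is not Dini. \hfill$\square$

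\end{document}
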